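\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\vp}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Uniqueness of Whitham solitary waves]{A comparison identity for solitary waves: uniqueness up to the highest wave in the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large solitary waves of the Whitham equation have been obtained by bifurcation, as limits of periodic waves, and by constrained maximisation. We classify all bell-shaped solitary waves. Each height up to that of the cusped wave is attained by exactly one of them, and they form a single real-analytic curve from the zero solution to a unique highest wave. The speed, in contrast, does not determine the wave. The Morse index grows logarithmically towards the end of the curve, there are infinitely many turning points, and infinitely many smooth waves travel at exactly the speed of the highest one. It follows that the waves given by the Orlicz-space maximisers of Arnesen, Ehrnstr\"om and Stefanov stay at a positive distance from the highest wave, contrary to what was expected. We also show that they are spectrally stable. The proofs rest on an identity for the difference of two waves of arbitrary speeds, and are not computer-assisted.
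\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to determine the full set of bell-shaped solitary waves in a nonlocal model for shallow water. For the Euler equations, solitary waves up to the wave of greatest height go back to Amick and Toland \cite{AT}. The matched expansions of Longuet-Higgins and Fox \cite{LHF} predict that the speed oscillates as the highest wave is approached. Plotnikov \cite{Pl} proved that the speed does not determine a solitary wave, by showing that the Morse index is unbounded, and Buffoni, Dancer and Toland \cite{BDT} took up this method for periodic waves. Such results concern a given branch. It is a separate matter to show that the branch contains every wave.

We consider both questions for the Whitham equation
\begin{equation}\label{eq:whitham}
\eta_t+K*\eta_x+(\eta^2)_x=0,\qquad \widehat K(\xi)=m(\xi)=\Big(\frac{\tanh\xi}{\xi}\Big)^{1/2}.
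\end{equation}
Its small solitary waves were found by Ehrnstr\"om--Groves--Wahl\'en \cite{EGW}, and again by Stefanov--Wright \cite{SW}, who also proved their spectral stability. Ehrnstr\"om--Wahl\'en \cite{EW} constructed a highest periodic wave and proved that $K$ is completely monotone. Truong--Wahl\'en--Wheeler \cite{TWW} showed that small solitary waves are unique, and continued them to a global curve, with a highest wave as a subsequential limit. Ehrnstr\"om--Nik--Walker \cite{ENW} found a solitary wave of each relative height. The cusp of a highest wave was determined by Ehrnstr\"om--M{\ae}hlen--Varholm \cite{EMV}, and its higher derivatives recently by Lien \cite{Lien}. Beyond small amplitudes, the uniqueness results known to us are local and computer-assisted: see Enciso--G\'omez-Serrano--Vergara \cite{EGV} for a highest periodic wave, and Cadiot \cite{Cad} for individual solitary waves and their stability. A turning point on the periodic branch was observed numerically in \cite{EK}.

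Our starting point is the work of Arnesen--Ehrnstr\"om--Stefanov \cite{AES}. They maximise $\dpr{f}{K*f}$ on the unit sphere of an Orlicz space depending on a parameter $\alpha$, and obtain a solitary wave for each $\alpha$ at or above a threshold $\alpha_0$. They leave open whether the maximiser at $\alpha_0$ is unique and gives a highest wave, and they expect that it does.

A travelling wave $\eta=\vp(x-\mu t)$ that vanishes at infinity solves
\begin{equation}\label{eq:steady}
\mu\vp-\vp^2=K*\vp .
\end{equation}
By a \emph{solitary wave} we shall mean a pair $(\vp,\mu)$ satisfying \eqref{eq:steady} almost everywhere, where $\vp\neq0$ is bell-shaped and tends to zero at infinity. Bell-shapedness is no restriction below the maximal height: a continuous, decaying solution with $\mu>1$ and $\sup\vp<\frac\mu2$ is a translate of a bell-shaped one, by Bruell--Ehrnstr\"om--Pei \cite{BEP} (see \cite[Prop.~2.1]{TWW}). We write
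\begin{equation}\label{eq:udelta}
A=\vp(0),\qquad u=\tfrac\mu2-\vp,\qquad \de=u(0)=\tfrac\mu2-A,
\end{equation}
so that $A$ is the height, and $\de=0$ characterises highest waves.

The idea is as follows. In terms of $u$, equation \eqref{eq:steady} says that $u^2-K*u$ is constant. The difference $z=u_1-u_2$ of two waves therefore makes $Uz-K*z$ constant, where $U=u_1+u_2$ increases on the positive half-line. Complete monotonicity of $K$ then gives
\[
\big(U(\infty)-1\big)z(\infty)^2+\int_0^\infty U'z^2\dd x\le U(0)z(0)^2 .
\]
Since $U(\infty)>1$, \emph{two waves with the same $\de$ coincide, whatever their speeds}. This inequality belongs to the family of Hamiltonian estimates of Cabr\'e--Sol\`a-Morales \cite{CS}. Frank--Lenzmann--Silvestre \cite{FLS} used such an estimate to show that a decaying radial solution of a fractional Schr\"odinger equation with monotone potential is determined by its value at the origin. Ahrend--Lenzmann \cite{AL} gave a Laplace-transform version for the half-Laplacian. We also borrow the combination of non-degeneracy and continuation from \cite{FL,AL}. What we add is that the constant forcing caused by a difference in speed contributes with a favourable sign. This takes the place of the scaling invariance that \eqref{eq:steady} lacks.

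Section~\ref{sec:prelim} collects properties of the kernel and of solitary waves. Among them is the bound $\mu<\frac43$, which improves the bound $\mu<2$ of \cite{AES}.

Section~\ref{sec:comparison} proves the comparison identity. Applied to differences and to the linearisation, it shows that there is exactly one wave for each $\de\in[0,\frac12)$, and that the dependence on $\de>0$ is analytic.

Section~\ref{sec:delta} studies the resulting curve. We first show that the height is strictly monotone along it. This requires a covariance inequality and a lower bound on the speed. We then show that the Morse index is asymptotic to an explicit multiple of $\log(1/\de)$ as $\de\to0$. As in \cite{Pl}, and in the elliptic problems of Joseph--Lundgren \cite{JL}, the growth of the index comes from the singular limiting solution. Here it forces the speed to cross that of the highest wave infinitely often.

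In Section~\ref{sec:main} we locate the maximisers of \cite{AES} on the curve. They have Morse index one, and so cannot approach the highest wave. The main result is Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
We write $\lesssim$ for inequality up to a uniform positive factor, and $\dpr{\cdot}{\cdot}$ for the inner product of $L^2(\R)$. A function is \emph{bell-shaped} if it is even, non-negative and non-increasing on $(0,\infty)$. The Fourier transform is $\hat f(\xi)=\int f(x)e^{-ix\xi}\dd x$. Let $X$ be the space of even functions in $W^{1,1}(\R)$. It is a Banach algebra, embedded in $C_0(\R)\cap L^2(\R)$.

\subsection{The kernel $K$}
Put $k_s(x)=\frac s2e^{-s|x|}$ and $K_0(x)=(2\pi|x|)^{-1/2}$.

\begin{lemma}\label{lem:kernel}
The kernel $K$ has the following properties.
\begin{itemize}
\item[(i)] $K=\int k_s\dd\sigma(s)$ for an absolutely continuous probability measure $\sigma$ on $[\frac\pi2,\infty)$. In particular, $\int K=1$, $\int|x|K<\infty$, and
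\[
G(x,y):=K(x-y)-K(x+y)>0\qquad\text{for }x,y>0 .
\]
\item[(ii)] $K-K_0$ is bounded, $K\in L^{3/2}$, and $0\le\dpr{\psi}{K*\psi}\le\dpr{\psi}{K_0*\psi}$ for compactly supported $\psi\in L^2$.
\item[(iii)] $\int_{-y}^yK\dd x\le(8y/\pi)^{1/2}$ for $y>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the formula
\[
K(x)=\frac1\pi\sum_{n\ge1}\int_{(2n-1)\pi/2}^{n\pi}e^{-s|x|}\Big(\frac{|\tan s|}{s}\Big)^{1/2}\dd s
\]
of \cite[Section 2]{EW}, together with $m(0)=1$. Part (ii) holds because $\widehat{K_0}-m=|\xi|^{-1/2}-m$ is positive and integrable. For (iii), we have
\[
\int_{-y}^y(K_0-K)\dd x=\frac2\pi\int_0^\infty\frac{1-\sqrt{\tanh\xi}}{\xi^{3/2}}\,\sin(y\xi)\dd\xi\ge0,
\]
since the factor in front of the sine is positive and decreasing.
\end{proof}

We denote integration in $s$ against $\sigma$ by $\E$, and the corresponding variance and covariance by $\Var$ and $\Cov$. For a bounded function $f$, let $[f]_s=(k_s*f)(0)$.

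\begin{lemma}\label{lem:halfline}
For $f\in X$, let
\[
P_s(x)=s\int_0^\infty e^{-sy}f(x-y)\dd y,\qquad Q_s(x)=s\int_0^\infty e^{-sy}f(x+y)\dd y .
\]
Then
\[
(K*f)(x)=\tfrac12\E\big(P_s(x)+Q_s(x)\big),\qquad -2\int_x^\infty f\,(K*f)'\dd y=\E\big(P_s(x)Q_s(x)\big).
\]
At the origin, $P_s(0)=Q_s(0)=[f]_s$.
\end{lemma}

\begin{proof}
We have $k_s*f=\frac12(P_s+Q_s)$, $P_s'=s(f-P_s)$ and $Q_s'=s(Q_s-f)$. Hence
\[
(P_sQ_s)'=sf(Q_s-P_s)=2f\,(k_s*f)'.
\]
Integrate over $(x,\infty)$, and then in $s$. Fubini's theorem applies because $\|(k_s*f)'\|_{L^1}\le\|f'\|_{L^1}$. The last statement is the evenness of $f$.
\end{proof}

\subsection{Bell-shaped solutions}
The first part of the next lemma is essentially contained in \cite[Prop.~5.1]{AES} and \cite[Prop.~2.2]{TWW}.

\begin{lemma}\label{lem:waves}
Let $(\vp,\mu)$ be a solitary wave. Then $\vp\in X$, $\vp\le\frac\mu2$, $\mu>1$, and $\vp'<0$ almost everywhere on $(0,\infty)$. With $a_s=[\vp]_s$ one has
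\begin{equation}\label{eq:moments}
\E a=\mu A-A^2,\qquad \E a^2=\mu A^2-\tfrac43A^3,
\end{equation}
and
\begin{equation}\label{eq:bounds}
\mu<\tfrac43,\qquad \mu-1<\tfrac23A,\qquad \tfrac\mu2+\de<1 .
\end{equation}
In particular $\de\in[0,\frac12)$.
\end{lemma}

\begin{proof}
Since $\vp(\mu-\vp)=K*\vp>0$, the function $\vp$ is bounded, and hence of bounded variation. Thus $K*\vp$ is absolutely continuous, with
\begin{equation}\label{eq:derivative}
(K*\vp)'(x)=\int_{(0,\infty)}G(x,y)\dd\vp(y)<0\qquad\text{for almost every }x>0 .
\end{equation}
If $\vp\ge\frac\mu2$ on an interval in $(0,\infty)$, then $\mu\vp-\vp^2$ is non-decreasing there, contrary to \eqref{eq:derivative}. Hence $\vp=\frac\mu2-(\frac{\mu^2}4-K*\vp)^{1/2}$, and the radicand is positive away from the origin. This representative is continuous, bell-shaped, and locally absolutely continuous away from the origin. It is therefore absolutely continuous, with $\vp'\in L^1$. By \eqref{eq:derivative}, $\vp'<0$ almost everywhere on $(0,\infty)$.

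The integral $\int_{-R}^R(\vp(x-y)-\vp(x))\dd x$ is bounded by $2A|y|$, and tends to zero as $R\to\infty$. Integrating it against $K(y)$ gives
\[
\lim_{R\to\infty}\int_{-R}^R\vp\,(\mu-1-\vp)\dd x=0 .
\]
This forces $\mu>1$. The integrand then exceeds $\frac12(\mu-1)\vp$ for large $|x|$, so $\vp\in L^1$.

Inserting $K*\vp=\mu\vp-\vp^2$ in Lemma~\ref{lem:halfline} gives \eqref{eq:moments}. As $a_s$ is strictly increasing in $s$, its variance is positive. With $w=\mu-A=\frac\mu2+\de$, this reads
\begin{equation}\label{eq:vara}
\Var a=A^2\big(w-w^2-\tfrac13A\big)>0 .
\end{equation}
So $w<1$ and $\mu=w+A<4w-3w^2\le\frac43$. Finally,
\[
\mu-1<(1-w)(3w-1)<2(1-w)=2A-2(\mu-1). \qedhere
\]
\end{proof}

We shall quote two further facts. A solitary wave is smooth wherever $\vp<\frac\mu2$ \cite[Thm 5.1]{EW}. If $\de=0$, then by \cite[Main Theorem and its corollary]{EMV},
\begin{equation}\label{eq:cusp}
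\lim_{x\to0}\frac{u(x)}{|x|^{1/2}}=\sqrt{\frac\pi8}.
\end{equation}

\section{The comparison problem}\label{sec:comparison}
Throughout this section $U=U_\infty-W$, with $U_\infty\in\R$ and $W\in X$. We define
\[
L_Uf=Uf-K*f,\qquad M_U(f,d)=\big(L_Uf+dW,\;d-f(0)\big),
\]
where $(f,d)\in X\times\R$. The operator $M_U$ governs differences of waves. Indeed, subtracting the equations for two solitary waves gives
\begin{equation}\label{eq:secant}
M_{u_1+u_2}\big(\vp_1-\vp_2,\tfrac12(\mu_1-\mu_2)\big)=(0,\de_1-\de_2),
\end{equation}
in which $U_\infty=\frac12(\mu_1+\mu_2)$ and $W=\vp_1+\vp_2$.

\subsection{The identity}

\begin{proposition}\label{prop:identity}
Let $(f,d)\in X\times\R$ satisfy $L_Uf+dW=0$, and put $z=d-f$. Then
\begin{equation}\label{eq:identity}
(U_\infty-1)d^2+\int_0^\infty U'z^2\dd x+\E[z]_s^2=U(0)z(0)^2 .
\end{equation}
\end{proposition}

\begin{proof}
The equation says that $Uz-K*z=(U_\infty-1)d$, so $(Uz)'=-(K*f)'$. Multiply by $2z$ and integrate over $(0,\infty)$. Since $2z(Uz)'=(Uz^2)'+U'z^2$, the left-hand side becomes
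\[
U_\infty d^2-U(0)z(0)^2+\int_0^\infty U'z^2\dd x .
\]
By Lemma~\ref{lem:halfline}, the right-hand side becomes
\[
-2\int_0^\infty(d-f)(K*f)'\dd x=2d\E[f]_s-\E[f]_s^2=d^2-\E[z]_s^2 . \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:two}
Any two solitary waves satisfy
\[
\Big(\frac{\mu_1+\mu_2}2-1\Big)(\mu_1-\mu_2)^2\le4(\de_1+\de_2)(\de_1-\de_2)^2
\]
and
\[
\|u_1-u_2\|_{L^\infty}^3\le4(\de_1+\de_2)(\de_1-\de_2)^2 .
\]
In particular, there is at most one solitary wave for each $\de\ge0$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:identity} to \eqref{eq:secant}, where $z=u_1-u_2$. All terms on the left are non-negative, and the right-hand side is $(\de_1+\de_2)(\de_1-\de_2)^2$. This gives the first estimate. Both $u_1$ and $u_2$ increase on $(0,\infty)$, so $|z'|\le U'$ there, and
\[
|z(x)|^3\le|z(0)|^3+3\int_0^\infty U'z^2\dd y\le|\de_1-\de_2|^3+3(\de_1+\de_2)(\de_1-\de_2)^2 . \qedhere
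\]
\end{proof}

\subsection{A family of linear problems}
We call $U$ \emph{admissible} if $U_\infty>1$, $U(0)>0$, and $U'>0$ almost everywhere on $(0,\infty)$. By Lemma~\ref{lem:waves}, $u_1+u_2$ is admissible whenever $\de_1+\de_2>0$. For any bounded even function $V$, let $N(V)$ be the supremum of the dimensions of subspaces of $L^2_{\rm even}$ on which $\dpr{V\psi-K*\psi}{\psi}$ is negative definite.

\begin{lemma}\label{lem:linear}
Let $U$ be admissible.
\begin{itemize}
\item[(i)] $M_U$ is an isomorphism of $X\times\R$. We write $(f_U,d_U)=M_U^{-1}(0,1)$.
\item[(ii)] The essential spectrum of $L_U$ on $L^2$ lies in $(0,\infty)$. In particular, $N(U)<\infty$.
\item[(iii)] $L_U$ has a non-trivial kernel in $L^2_{\rm even}$ exactly when $d_U=0$. The kernel is then spanned by $f_U$, and $\dpr{W}{f_U}\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) With $g=U^{-1}-U_\infty^{-1}\in X$ we have
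\[
U^{-1}L_Uf=(f-U_\infty^{-1}K*f)-g\,K*f .
\]
The first term is invertible on $X$ by a Neumann series. The second is compact. To see this, approximate $K$ in $L^1$ by an even $K_1\in C_c^\infty$. If $f_n$ is bounded in $X$, then $K_1*f_n$ is bounded in $C^2$, and a subsequence converges boundedly in $C^1_{\rm loc}$. Along it, $g\,K_1*f_n$ converges in $X$ by dominated convergence. Thus $L_U$, and with it $M_U$, is Fredholm of index zero. If $M_U(f,d)=0$, then $z(0)=0$ in \eqref{eq:identity}, whence $d=0$ and $z=0$.

(ii) Convolution with $K$ followed by multiplication with a $C_0$-function is compact on $L^2$. Hence $L_U$ is a compact perturbation of $U^{1/2}(1-U_\infty^{-1}K*{})U^{1/2}$, which is bounded below by $U(0)(1-U_\infty^{-1})>0$.

(iii) Let $\zeta\in L^2_{\rm even}$ and $L_U\zeta=0$. Then $U_\infty\zeta-K*\zeta=W\zeta\in L^1$, so $\zeta\in L^1$ by the Neumann series. Choose $K_1$ so close to $K$ that $T=U^{-1}(K-K_1)*{}$ is a contraction on both $L^1$ and $X$. Then $\zeta=(1-T)^{-1}(U^{-1}K_1*\zeta)\in X$. Now $M_U(\zeta,0)=(0,-\zeta(0))$, so
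\[
(\zeta,0)=-\zeta(0)\,(f_U,d_U).
\]
A non-zero $\zeta$ is therefore a multiple of $f_U$, and forces $d_U=0$. Conversely, if $d_U=0$, then $L_Uf_U=0$ and $f_U(0)=-1$. In that case, solve $M_U(f,d)=(f_U,0)$ and pair the first component with $f_U$. This gives $d\dpr{W}{f_U}=\|f_U\|_{L^2}^2>0$.
\end{proof}

\begin{lemma}\label{lem:crossing}
Let $U_\de$ be admissible for $\de$ in an open interval, with $(U_\infty,W)$ continuous in $\R\times X$. Assume that $d(\de)=d_{U_\de}$ has only isolated zeros. Then $N(U_\de)$ is constant between the zeros. Its values on the two sides of a zero differ by one if $d$ changes sign there, and agree otherwise. Its value at the zero differs from these by at most one.
\end{lemma}

\begin{proof}
The operators $L_{U_\de}$ are norm-continuous on $L^2_{\rm even}$, so the first claim follows from Lemma~\ref{lem:linear}. Near a zero $\bar\de$ there is a single small eigenvalue $\gamma(\de)$. It is simple, with a continuous normalised eigenfunction $e(\de)$, and the number of other negative eigenvalues is constant. Pairing $L_Uf_U+d_UW=0$ with $e$ gives
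\[
\gamma\,\dpr{f_U}{e}=-d\,\dpr{W}{e}.
\]
By Lemma~\ref{lem:linear}(iii), both inner products are non-zero at $\bar\de$, and hence nearby. So $\gamma$ changes sign at $\bar\de$ exactly when $d$ does.
\end{proof}

The linearisation of \eqref{eq:steady} at a wave is $L_{2u}=\mu-2\vp-K*{}$. On odd functions it is handled by the usual ground-state representation.

\begin{lemma}\label{lem:odd}
If $\de>0$, then $\vp'\in L^2$, and $L_{2u}$ is non-negative on $L^2_{\rm odd}$, with kernel spanned by $\vp'$.
\end{lemma}

\begin{proof}
We have $2u\vp'=K*\vp'$, $u\ge\de$ and $K\in L^{3/2}$. Two applications of Young's inequality give $\vp'\in L^1\cap L^3\subset L^2$. On $(0,\infty)$, the function $p=-\vp'>0$ satisfies $2up=\int_0^\infty G(\cdot,y)p(y)\dd y$. For odd $\psi$, it follows that
\[
\dpr{L_{2u}\psi}{\psi}=\int_0^\infty\!\!\int_0^\infty G(x,y)p(x)p(y)\Big(\frac{\psi(x)}{p(x)}-\frac{\psi(y)}{p(y)}\Big)^2\dd x\dd y . \qedhere
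\]
\end{proof}

\subsection{Continuation in $\de$}
From now on a dot denotes differentiation with respect to $\de$.

\begin{proposition}\label{prop:curve}
For each $\de\in[0,\frac12)$ there is exactly one solitary wave $(\vp_\de,\mu_\de)$ with $\frac12\mu_\de-\vp_\de(0)=\de$. The map $\de\mapsto(\vp_\de,\mu_\de)$ is continuous from $[0,\frac12)$ to $C_0\times\R$, and tends to $(0,1)$ as $\de\to\frac12$. It is real-analytic from $(0,\frac12)$ to $X\times\R$, with
\begin{equation}\label{eq:tangent}
M_{2u_\de}\big(\dot\vp_\de,\tfrac12\dot\mu_\de\big)=(0,1).
\end{equation}
\end{proposition}

\begin{proof}
Let $I\subset[0,\frac12)$ be the set of $\de$ for which a wave exists. It contains a positive number, by \cite[Thm 5.2]{AES} or \cite{TWW}. Since $\mu=2u(\infty)$, Corollary~\ref{cor:two} shows that $(\vp_\de,\mu_\de)$ is uniformly continuous on $I$. If $I\ni\de_n\to\de<\frac12$, the waves thus converge uniformly to a bell-shaped solution in $C_0$. Its height is $\frac\mu2-\de\ge\frac12-\de>0$, so $I$ is closed in $[0,\frac12)$.

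We next show that $I\cap(0,\frac12)$ is open. Let $(\vp,\mu)$ be a wave with parameter $\de_1>0$. The polynomial map
\[
(\vp,\mu)\mapsto\big(\mu\vp-\vp^2-K*\vp,\ \tfrac\mu2-\vp(0)\big)
\]
on $X\times\R$ has derivative $M_{2u}(f,d)$ in the direction $(f,2d)$. By Lemma~\ref{lem:linear}(i) and the inverse function theorem, it takes the value $(0,\de)$ along an analytic curve $(\tilde\vp,\tilde\mu)$, defined for $\de$ near $\de_1$.

We must check that $\tilde\vp$ is bell-shaped. By Lemmas~\ref{lem:linear}(ii) and~\ref{lem:odd}, zero is a simple, isolated eigenvalue at the bottom of the spectrum of $L_{2u}$ on $L^2_{\rm odd}$. The nearby operator $\tilde L=\tilde\mu-2\tilde\vp-K*{}$ therefore has only one spectral point below a fixed positive number. That point is zero, since $\tilde L\tilde\vp'=0$, and $\tilde\vp'\in L^2\setminus\{0\}$ as in Lemma~\ref{lem:odd}. So $\tilde\vp'$ minimises the quadratic form of $\tilde L$ on odd functions. If it changed sign on $(0,\infty)$, replacing it there by its modulus would lower the form, because $G>0$. Hence $\tilde\vp$ is monotone on $(0,\infty)$. As $\tilde\vp(0)>0=\tilde\vp(\infty)$, it is bell-shaped.

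We conclude that $I=[0,\frac12)$. By uniqueness the local curves coincide with $(\vp_\de,\mu_\de)$, which gives analyticity and \eqref{eq:tangent}. Finally, \eqref{eq:bounds} gives $1<\mu_\de<2-2\de$ and $\vp_\de(0)<1-2\de$.
\end{proof}

\section{Dependence on the parameter $\de$}\label{sec:delta}

\subsection{The height}
To replace $\de$ by the height $A$, we need a lower bound for the speed. Let $\kappa=(\mu-1)/A$. By \eqref{eq:bounds}, $\kappa\in(0,\frac23)$.

\begin{lemma}\label{lem:kappa}
If $A\le\frac37$, then $\kappa>\frac16$. If $A\le\frac12$, then $\kappa>\frac18$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:halfline} with $f=\vp$ gives $\E(P_s+Q_s)=2(\mu\vp-\vp^2)$ and $\E(P_sQ_s)=\mu\vp^2-\frac43\vp^3$ at every point. Therefore
\[
\E\big((P_s-\vp)(\vp-Q_s)\big)=\vp^2\big(\mu-1-\tfrac23\vp\big).
\]
Choose $x>0$ with $\vp(x)=\frac32\kappa A$, so that the right-hand side vanishes. Since $Q_s(x)<\vp(x)$ for all $s$, there is an $s\ge\frac\pi2$ with $P_s(x)\le\vp(x)$. Let $p=-\vp'$. Inserting $\vp(y)=\int_{|y|}^\infty p$ in the definition of $P_s$, we find
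\[
P_s(x)-\vp(x)=e^{-sx}\Big(\int_0^x2\sinh(sy)p(y)\dd y-\int_x^\infty e^{-sy}p(y)\dd y\Big).
\]
As $2\sinh(sy)\ge\pi y$, it follows that $\pi\int_0^xyp(y)\dd y\le\vp(x)$. Lemma~\ref{lem:kernel}(iii) and the Cauchy--Schwarz inequality now give
\begin{align*}
A(\mu-A)=(K*\vp)(0)&=\int_0^\infty p(y)\int_{-y}^yK(t)\dd t\dd y\\
&\le\Big(\frac8\pi\Big)^{1/2}\int_0^xy^{1/2}p(y)\dd y+\vp(x)\\
&\le\frac1\pi\Big(8\vp(x)\big(A-\vp(x)\big)\Big)^{1/2}+\vp(x).
\end{align*}
After division by $A$, this is
\[
1-\tfrac32\kappa-A(1-\kappa)\le\tfrac1\pi\sqrt{6\kappa(2-3\kappa)} .
\]
The left-hand side decreases in both $A$ and $\kappa$, and the right-hand side increases for $\kappa\le\frac13$. The inequality fails at $(A,\kappa)=(\frac37,\frac16)$, where $\frac{11}{28}>0.392>\frac1\pi\sqrt{3/2}$. It also fails at $(\frac12,\frac18)$, where $\frac38>0.36>\frac1\pi\sqrt{39/32}$.
\end{proof}

\begin{proposition}\label{prop:height}
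Both the height $A=\vp_\de(0)$ and the relative height $2A/\mu_\de$ have strictly negative derivative on $(0,\frac12)$.
\end{proposition}

\begin{proof}
Suppose that $\dot A=0$ at some point. Since $A=\frac\mu2-\de$, we then have $\dot\mu=2$. Put $b_s=[\dot\vp]_s=\dot a_s$. Differentiating \eqref{eq:moments} gives
\[
\E b=2A,\qquad \E(ab)=A^2 .
\]
Apply Proposition~\ref{prop:identity} to \eqref{eq:tangent}, with $d=1$, $z=1-\dot\vp$ and $z(0)=1$. The integral in \eqref{eq:identity} is positive, so
\[
\mu-1+\E(1-b)^2<\mu-2A,\qquad\text{that is,}\qquad \Var b<2A(1-2A).
\]
In particular $A<\frac12$. Let $y=2(\mu-A)-1=1-2A+2\kappa A$. From \eqref{eq:moments} and \eqref{eq:vara},
\[
\Cov(a,b)=-A^2y,\qquad \Var a=A^2\Big(\frac{1-y^2}4-\frac A3\Big).
\]
The inequality $\Cov(a,b)^2\le\Var a\,\Var b$ thus yields $Ay^2\le(1-2A)\big(\frac{1-y^2}2-\frac{2A}3\big)$, or
\begin{equation}\label{eq:necessary}
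y^2\le(1-2A)\big(1-\tfrac43A\big).
\end{equation}
If $A\le\frac37$, Lemma~\ref{lem:kappa} gives $y>1-\frac53A>0$. If $\frac37<A<\frac12$, it gives $y>1-\frac74A>0$. In the respective cases,
\begin{align*}
\big(1-\tfrac53A\big)^2-(1-2A)\big(1-\tfrac43A\big)&=\tfrac19A^2>0,\\
\big(1-\tfrac74A\big)^2-(1-2A)\big(1-\tfrac43A\big)&=\tfrac1{48}A(19A-8)>0 .
\end{align*}
Both contradict \eqref{eq:necessary}, so $\dot A$ never vanishes. Since $A$ is positive and tends to zero as $\de\to\frac12$, we get $\dot A<0$, that is, $\dot\mu<2$. Then $\de\dot\mu<1<\mu$, so $2A/\mu=1-2\de/\mu$ has negative derivative as well.
\end{proof}

\subsection{The limit as $\de\to0$}
Corollary~\ref{cor:two} gives the rates
\begin{equation}\label{eq:rates}
\|u_\de-u_0\|_{L^\infty}\le4^{1/3}\de,\qquad |\mu_\de-\mu_0|\lesssim\de^{3/2}.
\end{equation}
By \eqref{eq:cusp}, the two terms of $L_{2u_0}$ have the same homogeneity at the crest, and so we pass to a logarithmic variable. For even $\psi$ with compact support in $\R\setminus\{0\}$, put $\Phi(\tau)=\sqrt2\,e^{3\tau/4}\psi(e^\tau)$. Then
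\begin{equation}\label{eq:mellin}
\int|x|^{1/2}\psi^2\dd x=\|\Phi\|_{L^2}^2,\qquad \dpr{\psi}{K_0*\psi}=\dpr{\Phi}{h*\Phi},
\end{equation}
where
\[
h(\tau)=\frac1{\sqrt{2\pi}}\Big(\big|2\sinh\tfrac\tau2\big|^{-1/2}+\big(2\cosh\tfrac\tau2\big)^{-1/2}\Big)\in L^1(\R).
\]
The formula for the Fourier transform of a power function gives
\[
\hat h(\xi)=\big(K_0*|\cdot|^{-\frac34-i\xi}\big)(1)=\frac1{\sqrt2}\left|\frac{\Gamma(\frac18+\frac{i\xi}2)}{\Gamma(\frac38+\frac{i\xi}2)}\right|^2 .
\]
By the product formula for $\Gamma$, this is strictly decreasing in $|\xi|$, and it tends to zero. Moreover $\hat h(0)\ge(2\pi)^{-1/2}\int e^{-|\tau|/4}\dd\tau>3$. For $\lambda\in(0,3)$, let $\omega_\lambda>0$ solve $\hat h(\omega_\lambda)=\lambda$. We write $\omega$ for its value at $\lambda=\sqrt{\pi/2}$. Thus $\omega\approx0.83$ is the unique positive root of
\begin{equation}\label{eq:omega}
\big|\Gamma(\tfrac18+\tfrac{i\omega}2)\big|^2=\sqrt\pi\,\big|\Gamma(\tfrac38+\tfrac{i\omega}2)\big|^2 .
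\end{equation}

We shall use the eigenvalue distribution theorem of Kac, Murdock and Szeg\H{o} \cite{KMS}. It says that convolution with $h$, compressed to an interval of length $\ell\to\infty$, has $(\frac{1}{2\pi}|\{\hat h>\lambda\}|+o(1))\ell$ eigenvalues above $\lambda>0$, provided that $\{\hat h=\lambda\}$ is a null set. The statement for $h\in L^1$ follows from that for Schwartz kernels, since an $L^1$-small change of kernel is small in operator norm.

\begin{proposition}\label{prop:index}
Let $V_\de$ be bounded even functions with $\|V_\de-2u_0\|_{L^\infty}\lesssim\de$. Then
\[
\liminf_{\de\to0}\frac{N(V_\de)}{\log(1/\de)}\ge\frac{2\omega}\pi .
\]
In particular $N(2u_0)=\infty$. If also $V_\de\ge\de$, then the quotient converges to $2\omega/\pi$.
\end{proposition}

\begin{proof}
Let $c=\sqrt{\pi/2}$ and fix $\eta\in(0,\frac12)$. For $\psi$ supported in $[-r,r]$ we have
\begin{equation}\label{eq:L1}
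\|\psi\|_{L^1}^2\le4\sqrt r\int|x|^{1/2}\psi^2\dd x .
\end{equation}
By Lemma~\ref{lem:kernel}(ii) and \eqref{eq:cusp}, we can therefore choose $r$ small and $R$ large such that
\[
|\dpr{\psi}{(K-K_0)*\psi}|\le\eta\int|x|^{1/2}\psi^2\dd x
\]
for all such $\psi$, and
\[
\big|V_\de(x)-c|x|^{1/2}\big|\le\eta|x|^{1/2}\qquad\text{on }\ \Omega_\de=\{R\de^2\le|x|\le r\}.
\]
In the variable $\tau$, the set $\Omega_\de$ is an interval of length $2\log(1/\de)+O(1)$. The compression of $h*{}$ to this interval has
\[
\nu(\lambda,\de)=\Big(\frac{2\omega_\lambda}\pi+o(1)\Big)\log\frac1\de
\]
eigenvalues above $\lambda$. By \eqref{eq:mellin}, the form $\dpr{V_\de\psi-K*\psi}{\psi}$ is negative definite on the span of the eigenfunctions with eigenvalue above $c+2\eta$. So $N(V_\de)\ge\nu(c+2\eta,\de)$, and $\eta\to0$ gives the lower bound. The choice $V_\de=2u_0$ gives $N(2u_0)=\infty$.

For the upper bound, let $\|\psi\|_V^2=\int V_\de\psi^2$ and $\|\psi\|_K^2=\dpr{\psi}{K*\psi}$. Split an even function as $\psi=\psi_1+\psi_2+\psi_3+\psi_4$, with the parts supported in
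\[
\{|x|<R\de^2\},\qquad\Omega_\de,\qquad\{r<|x|\le\rho\},\qquad\{|x|>\rho\}.
\]
After imposing $\nu(c-2\eta,\de)$ linear conditions, we have
\[
\|\psi_2\|_K^2\le\dpr{\psi_2}{K_0*\psi_2}\le\frac{c-2\eta}{c-\eta}\,\|\psi_2\|_V^2 .
\]
For large $\rho$ and small $\de$ one has $V_\de\ge\frac12(1+\mu_0)$ on $\{|x|>\rho\}$, so $\|\psi_4\|_K^2\le\frac2{1+\mu_0}\|\psi_4\|_V^2$. By \eqref{eq:L1},
\[
|\dpr{\psi_2}{K*\psi_4}|\lesssim\|K\|_{L^2(|x|>\rho-r)}\|\psi_2\|_V\|\psi_4\|_V .
\]
We may thus fix $\rho$ and $\theta<1$, independent of small $\de$, such that $\|\psi_2+\psi_4\|_K\le\theta\|\psi\|_V$.

Convolution with $K$ is compact on $L^2(-\rho,\rho)$, and $V_\de\ge u_0(r)>0$ for $|x|>r$ and small $\de$. A fixed number of linear conditions therefore ensures $\|\psi_3\|_K\le\frac{1-\theta}2\|\psi\|_V$. The same holds for $\psi_1$. Indeed, $\|\psi_1\|_K^2\le\dpr{\psi_1}{K_0*\psi_1}$, the eigenvalues of $K_0*{}$ on $L^2(-R\de^2,R\de^2)$ are $\de$ times those of the compact operator $K_0*{}$ on $L^2(-R,R)$, and $V_\de\ge\de$.

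By the triangle inequality, $\|\psi\|_K\le\|\psi\|_V$ on a subspace of codimension at most $\nu(c-2\eta,\de)+O(1)$. This bounds $N(V_\de)$, and we let $\eta\to0$.
\end{proof}

We apply this both to the linearisation and to the operator that compares a wave with the highest one.

\begin{corollary}\label{cor:oscillation}
Each of the functions $\dot\mu_\de$ and $\mu_\de-\mu_0$ changes sign at every point of some sequence $\de_k\to0$ with
\begin{equation}\label{eq:deltak}
\lim_{k\to\infty}\frac{\log(1/\de_k)}{k}=\frac\pi{2\omega}.
\end{equation}
\end{corollary}

\begin{proof}
Consider the admissible families $U_\de=2u_\de$ and $U_\de=u_\de+u_0$ on $(0,\frac12)$. By \eqref{eq:tangent} and \eqref{eq:secant}, the function $d(\de)$ of Lemma~\ref{lem:crossing} is
\[
\tfrac12\dot\mu_\de\qquad\text{and}\qquad\frac{\mu_\de-\mu_0}{2\de},
\]
respectively. Both are analytic. Neither vanishes identically, since $\mu_\de\to1<\mu_0$ as $\de\to\frac12$. Their zeros are thus isolated, and Lemma~\ref{lem:crossing} applies.

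By \eqref{eq:rates} and Proposition~\ref{prop:index}, $N(U_\de)\sim\frac{2\omega}\pi\log(1/\de)$ for both families. For each large $k$ there is therefore a zero $\de_k<\frac14$ of $d$ across which $N$ passes between $k-1$ and $k$. There $d$ changes sign, and $N(U_{\de_k})=k+O(1)$. As $N(U_\de)$ is bounded on compact subsets of $(0,\frac12)$, we get $\de_k\to0$, and then \eqref{eq:deltak}.
\end{proof}

\section{The set of all solitary waves}\label{sec:main}
We first recall the problem of \cite{AES}. For $\alpha>0$, let $\Psi$ be the even function given by
\[
\Psi(t)=\begin{cases}\alpha t^2-\frac13t^3,&0\le t\le\alpha,\\[2pt]
\frac23\alpha^3+\alpha^2(t-\alpha)+(t-\alpha)^3,&t\ge\alpha.\end{cases}
\]
One maximises $\dpr{f}{K*f}$ subject to $\int\Psi(f)\dd x=1$. A bell-shaped maximiser with $f(0)\le\alpha$ satisfies $K*f=\lambda\Psi'(f)$ for some $\lambda>0$. Then $\vp=\lambda f$ is a solitary wave with speed $\mu=2\alpha\lambda$ and relative height $f(0)/\alpha$. We call it a \emph{maximising wave}. These are the waves of \cite[Thm 5.2]{AES}, and they exist for all $\alpha\ge\alpha_0>0$. By \cite[Cor.~4.5]{AES}, at $\alpha=\alpha_0$ there are bell-shaped maximisers $f$ and $g$, possibly equal, with
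\begin{equation}\label{eq:threshold}
f(0)\le\alpha_0\le g(0).
\end{equation}

\begin{proposition}\label{prop:max}
There is a $\de_*>0$ such that every maximising wave has $\de\ge\de_*$. At such a wave, $L=L_{2u}$ has exactly one negative eigenvalue, and its kernel is spanned by $\vp'$. Moreover,
\[
\dot\mu\neq0,\qquad\frac{\mathrm d}{\mathrm d\mu}\|\vp\|_{L^2}^2>0,
\]
and $\partial_xL$ has no $L^2$-eigenvalue off the imaginary axis.
\end{proposition}

\begin{proof}
The function $\Psi''$ is Lipschitz, so the constraint is of class $C^2$ on $L^2\cap L^\infty$. It is regular at $f$, since $\dpr{f}{\Psi'(f)}>0$. We have $\lambda\Psi''(f)=\mu-2\vp$, and $\Psi'(f)$ is a multiple of $v:=K*\vp$. The second-order condition for a maximum, extended to $L^2$ by density, is therefore
\begin{equation}\label{eq:second}
\dpr{L\psi}{\psi}\ge0\qquad\text{for all }\psi\perp v .
\end{equation}
This holds also if $\de=0$, and gives $N(2u)\le1$. By Proposition~\ref{prop:index}, $N(2u_\de)\ge2$ for all sufficiently small $\de\ge0$. Hence $\de\ge\de_*$. As $L\vp=-\vp^2$, we have $\dpr{L\vp}{\vp}<0$. With Lemma~\ref{lem:odd}, this shows that $L$ has exactly one negative eigenvalue.

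We claim that $\dpr{L\psi}{\psi}>0$ for every non-zero even $\psi\perp\vp$. Since $v=L\vp+\mu\vp$, we have $\beta:=\dpr{\psi}{v}=\dpr{\psi}{L\vp}$. Apply \eqref{eq:second} to $\psi+t\vp$ with $t=-\beta/\dpr{\vp}{v}$. This gives
\[
\dpr{L\psi}{\psi}\ge\frac{2\beta^2}{\dpr{\vp}{v}}+t^2\int\vp^3\dd x\ge0 .
\]
If $\dpr{L\psi}{\psi}=0$, then $\beta=0$, and $\psi$ minimises the form on the even parts of both $\vp^\perp$ and $v^\perp$. So $L\psi$ is a multiple both of $\vp$ and of $v=(\mu-\vp)\vp$, whence $L\psi=0$. Lemma~\ref{lem:linear}(iii), with $W=2\vp$, then gives $\psi=0$. This proves the claim.

By \eqref{eq:tangent}, $L\dot\vp=-\dot\mu\vp$ and $\dot\vp\ne0$. The claim thus excludes $\dot\vp\perp\vp$, and we can write $\vp=\psi+t\dot\vp$ with $\psi\perp\vp$ even. Then
\[
0>\dpr{L\vp}{\vp}=\dpr{L\psi}{\psi}-t^2\dot\mu\dpr{\vp}{\dot\vp},
\]
so $\dot\mu\dpr{\vp}{\dot\vp}>0$. This gives $\dot\mu\ne0$ and the slope condition. The statement about the kernel follows from Lemmas~\ref{lem:linear}(iii) and~\ref{lem:odd}.

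Finally, let $\partial_xL\psi=\gamma\psi$ with $\psi\in L^2(\R;\mathbb C)$ and $\operatorname{Re}\gamma\ne0$. Pairing with $\vp$ gives $\psi\perp\vp$. Pairing with $L\psi$ and taking real parts gives $\dpr{L\psi}{\psi}=0$. By the claim and Lemma~\ref{lem:odd}, $\psi$ is a multiple of $\vp'$. So $L\psi=0$, and $\psi=0$.
\end{proof}

\begin{theorem}\label{thm:main}
The bell-shaped solitary waves of the Whitham equation are exactly the points of one curve
\[
[0,\tfrac12)\ni\de\mapsto(\vp_\de,\mu_\de),\qquad \tfrac12\mu_\de-\vp_\de(0)=\de,\qquad 1<\mu_\de<\tfrac43 .
\]
The curve is continuous in $C_0(\R)\times\R$, and tends to $(0,1)$ as $\de\to\frac12$. For $\de>0$ it is real-analytic in $W^{1,1}(\R)\times\R$, and the waves are smooth. It has the following properties.
\begin{itemize}
\item[(i)] For each $A\in(0,\frac12\mu_0]$ there is exactly one solitary wave of height $A$, and there is none of greater height. For each $q\in(0,1]$ there is exactly one with $\vp(0)=q\frac\mu2$. In particular, the highest wave $\vp_0$ is unique.
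\item[(ii)] As $\de\to0$, one has $\|\vp_\de-\vp_0\|_{L^\infty}\lesssim\de$ and $|\mu_\de-\mu_0|\lesssim\de^{3/2}$. The number of negative eigenvalues of $\mu_\de-2\vp_\de-K*{}$ on $L^2(\R)$ is
\[
\Big(\frac{2\omega}\pi+o(1)\Big)\log\frac1\de,
\]
where $\omega$ is given by \eqref{eq:omega}.
\item[(iii)] The speed has infinitely many local maxima and minima, and crosses the value $\mu_0$ infinitely often. Both the extrema and the crossings include a sequence satisfying \eqref{eq:deltak}. In particular, infinitely many smooth solitary waves have the same speed as the highest wave.
\item[(iv)] All maximising waves lie on the part $\de\ge\de_*>0$ of the curve, so none of them is the highest wave. They are non-degenerate, of Morse index one, and spectrally stable. Both inequalities in \eqref{eq:threshold} are strict, and the maximiser at $\alpha_0$ is not unique.
\end{itemize}
\end{theorem}

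\begin{proof}
The description of the curve is Lemma~\ref{lem:waves} and Proposition~\ref{prop:curve}, with smoothness from \cite[Thm 5.1]{EW}. By Proposition~\ref{prop:height}, the height and the relative height decrease strictly and continuously to zero from $\frac12\mu_0$ and $1$, respectively. This is (i).

The rates in (ii) follow from \eqref{eq:rates}. By Lemma~\ref{lem:odd}, the number of negative eigenvalues is $N(2u_\de)$, which is given by Proposition~\ref{prop:index}. Part (iii) is Corollary~\ref{cor:oscillation}.

The first two statements in (iv) are Proposition~\ref{prop:max}, since $\partial_xL$ is the linearisation of \eqref{eq:whitham} in the moving frame. Equality on either side of \eqref{eq:threshold} would give a maximising wave with $\de=0$. Hence $f(0)<\alpha_0<g(0)$, and $f\neq g$.
\end{proof}

\begin{remark}
The bell-shaped waves of \cite{TWW}, \cite{ENW} and \cite{AES} thus all lie on the same curve. The highest waves of the first two papers coincide, and the convergence to this wave holds along the whole curve. For maximising waves, Proposition~\ref{prop:max} verifies the spectral and slope conditions of Grillakis--Shatah--Strauss \cite{GSS}. We make no claim about nonlinear stability.
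\end{remark}

\begin{remark}
Two questions are not settled here. We have not shown that each $\alpha>\alpha_0$ gives only one maximising wave. Also, \eqref{eq:deltak} describes a sequence of turning points and a sequence of crossings, and we have not excluded further ones between them.
\end{remark}

\end{document}
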